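\documentclass[11pt,letterpaper]{amsart}

\title{Decomposition of countable Borel equivalence relations and cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=30truemm]{geometry}
\setlist[enumerate]{label=\textup{(\roman*)}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\hX}{\widehat{X}}
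\newcommand{\hE}{\widehat{E}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\begin{abstract}
We show that a countable Borel equivalence relation decomposes in a tree-like way along any finitely separating Borel family of walls. This extends Ishikura's decomposition theorem from Borel graphs with uniformly bounded degrees to all countable Borel equivalence relations. We deduce cohomological characterizations of free indecomposability and of accessibility, and we prove that a countable Borel equivalence relation is treeable if and only if its cohomological dimension is at most one. We also prove the almost stability theorem for equivalence relations, which answers a question of Pichot. An example shows that the metric control available in bounded degree is lost for locally finite graphs.
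\end{abstract}

\maketitle

\section{Introduction}

\subsection{Decomposition of equivalence relations}

\subsubsection*{Splittings of groups}
Fix a non-zero commutative unital ring $R$. For a finitely generated group $\Gamma$, the module $\Ho^1(\Gamma,R\Gamma)$ records the splittings of $\Gamma$ over finite subgroups. It vanishes exactly when there is no such splitting \cite{Sta}, and it is finitely generated exactly when $\Gamma$ is accessible \cite[Theorem 5.5]{Dun}. The almost stability theorem of Dicks and Dunwoody \cite[Chapter III]{DD} reaches beyond finitely generated groups: if any group $\Gamma$ acts on a set $S$ with finite stabilizers, then every invariant almost equality class of subsets of $S$ is the vertex set of a $\Gamma$-tree with finite edge stabilizers.

\subsubsection*{Borel graphs}
Throughout, $E$ is a countable Borel equivalence relation on a standard Borel space $X$. For a graph $G$, we write $d_G$ for the path metric, $E_G$ for the connectedness relation, and $G^k$ for the set of pairs at distance at most $k$. Graphs $G$ and $H$ on one set are \emph{Lipschitz equivalent} if $G\subset H^k$ and $H\subset G^k$ for some $k$. The relation $E$ is \emph{treeable} if $E=E_T$ for a Borel acyclic graph $T$.

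Structure trees have been applied to Borel graphs by Tserunyan \cite{Tse}, Jard\'on-S\'anchez \cite{Jar} and Pichot \cite{Pic2}, and median graphs by Chen, Poulin, Tao and Tserunyan \cite{CPTT}. Ishikura attached an algebra $R_G$ and cohomology groups to each graph $G$ of bounded degree and proved the following counterpart of Dunwoody's theorem.

\begin{thm}[{\cite[Theorem 5.3]{Ish}}]\label{ish}
If $G$ is a Borel graph with uniformly bounded degrees and the right $R_G$-module $\Ho^1(G,R_G)$ is finitely generated, then $G$ admits an injective Borel quasi-isometry to a free product $T\ast H$ of Borel graphs with uniformly bounded degrees, where $T$ is acyclic and $H$ is uniformly at most one-ended.
\end{thm}

The degree bound plays the role of finite generation, and all cuts in the proof have bounded boundaries in one fixed metric. Our main theorem needs neither a graph nor a condition on boundaries.

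\begin{dfn}
A \emph{wall} of $E$ is a non-empty proper subset $A$ of an $E$-class $\omega$. We put $\ol{A}=\omega\setminus A$. The wall \emph{separates} $x,y\in\omega$ if it contains exactly one of them. It \emph{divides} a set $\beta\subset\omega$ if both $\beta\cap A$ and $\beta\cap\ol{A}$ have at least two points.

A \emph{Borel wall system} is a family $\cC$ of walls, indexed by a standard Borel space, such that $\{(A,x)\in\cC\times X\mid x\in A\}$ is Borel and each pair in $E$ is separated by only finitely many members of $\cC$. The pairs in $E$ separated by no member form an equivalence relation $K(\cC)$.
\end{dfn}

\begin{dfn}
A \emph{block decomposition} of $E$ is a set $\cB$ of subsets of $E$-classes, called \emph{blocks}, each with at least two points, such that for every class $\omega$ the incidence graph between the points of $\omega$ and the blocks contained in $\omega$ is a tree. It is \emph{Borel} if the graph $G_\cB$ joining distinct points of a common block is Borel.
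\end{dfn}

Every free product decomposition of $E$ gives a block decomposition. Conversely, a Borel block decomposition becomes a free product $E_T\ast F$ on a larger space, where $T$ is acyclic and the non-trivial $F$-classes are copies of the blocks (Remark \ref{free}). For a wall $A$ of $E_G$, let $\partial_GA$ be the set of endpoints of the edges of $G$ that $A$ separates.

\begin{thmA}\label{A}
Let $\cC$ be a Borel wall system of a countable Borel equivalence relation $E$.
\begin{enumerate}
\item There is a Borel block decomposition of $E$ such that no wall of $\cC$ divides a block, and every $K(\cC)$-class with more than one point is a block.
\item Suppose that $E=E_G$ for a Borel graph $G$ with uniformly bounded degrees and that $\sup_{A\in\cC}\diam_G(\partial_GA)<\infty$. Then there are a Borel block decomposition $\cB$ of $E$ such that no wall of $\cC$ divides a block, and a Borel graph $G'\subset G_\cB$ on $X$ Lipschitz equivalent to $G$.
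\end{enumerate}
\end{thmA}

Part (i) is the main new result. Part (ii) is the bounded case, proved along the lines of \cite{Ish}. It implies Theorem \ref{ish} (Remark \ref{recover}), and it places the new graph on $X$ itself.

\subsubsection*{The algebra and cohomology}
We call a function into $R$ \emph{Borel} if it has countable image and Borel fibers. Let $\hX=X\times\N$, and let $\hE$ relate $(x,i)$ to $(y,j)$ whenever $(x,y)\in E$.

\begin{dfn}
Let $R_E$ be the algebra, under matrix multiplication, of Borel functions $a:\hE\to R$ all of whose rows $a(u,\cdot)$ are finitely supported. The Borel functions $\hX\to R$ form a left $R_E$-module $\cL$, with $(af)(u)=\sum_va(u,v)f(v)$. We set
\[
\Ho^n(E,M)=\Ext^n_{R_E}(\cL,M)
\]
for a left $R_E$-module $M$, and let $\cd_R(E)$ be the projective dimension of $\cL$.
\end{dfn}

This is the definition of \cite{Ish} with the uniform bounds removed and with $E$ replaced by $\hE$. The next notion is that of Alvarez and Gaboriau \cite[Definitions 4.1 and 4.5]{AG}, with block decompositions in place of free products.

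\begin{dfn}
A Borel block decomposition is \emph{inessential} if some Borel set meets each class in a single point or in a non-empty subset of a single block. The relation $E$ is \emph{freely indecomposable} if all its Borel block decompositions are inessential.
\end{dfn}

\begin{thmA}\label{B}
Let $E$ be a countable Borel equivalence relation on $X$.
\begin{enumerate}
\item $\Ho^1(E,R_E)=0$ if and only if $E$ is freely indecomposable.
\item The right $R_E$-module $\Ho^1(E,R_E)$ is finitely generated if and only if $E$ is the restriction to a Borel complete section of a countable Borel equivalence relation $E_T\ast F$, where $T$ is a Borel acyclic graph and $F$ is freely indecomposable.
\end{enumerate}
\end{thmA}

Part (ii) is the analog of Theorem \ref{ish} and its converse for arbitrary relations. It is a characterization; we do not construct a relation for which the two conditions fail.

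\subsection{Equivalence relations of cohomological dimension one}

Stallings and Swan showed that groups of integral cohomological dimension one are free \cite{Sta,Swa}. Ishikura obtained a version of the finitely generated case: a Borel graph of bounded degree has cohomological dimension at most one exactly when it is Lipschitz equivalent to a Borel acyclic graph \cite[Theorem 5.5]{Ish}. We prove the analog of the full theorem.

An \emph{$R$-linear treeing} of $E$ is a Borel map $c$ sending each $(x,y)\in E$ to a finite $R$-linear combination of pairs of points of the class of $x$, such that
\[
c(x,y)+c(y,z)=c(x,z)\quad\text{and}\quad\partial c(x,y)=y-x,
\]
where $\partial$ is the linear map with $\partial(u,v)=v-u$. A treeing gives an example: orient its edges, and let $c(x,y)$ be the signed sum of the edges on the path from $x$ to $y$.

\begin{thmA}\label{C}
For a countable Borel equivalence relation $E$, the following are equivalent:
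\begin{enumerate}
\item $E$ is treeable.
\item $\cd_R(E)\leq1$.
\item $E$ has an $R$-linear treeing.
\end{enumerate}
\end{thmA}

Another notion of cohomological dimension for Borel equivalence relations is studied in \cite{BILV}, where it is shown to be at most one for treeable relations. We do not compare the two notions.

\subsubsection*{Applications}
Chen, Tserunyan and Tucker-Drob \cite{CTT} recently solved a problem of Jackson, Kechris and Louveau \cite{JKL} by proving that $E$ is treeable if it has a treeable subrelation $F$ of finite index. Their theorem is a special case of Theorem \ref{C}, by the usual transfer argument. Fix Borel maps $\varphi_i$ whose graphs have union $E$. Given an $F$-class $\sigma$ in an $E$-class $\omega$, extend the tree on $\sigma$ to $\omega$ by joining each $x\in\omega\setminus\sigma$ to the first $\varphi_i(x)$ that lies in $\sigma$. This gives finitely many trees on $\omega$, and the average of their path maps is a $\mathbb{Q}$-linear treeing.

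Theorem \ref{A} also shows that Borel median graphs with smooth hyperplanes generate treeable relations (Corollary \ref{median}); the case of finite hyperplanes is in \cite{CPTT}. Finally, it yields the almost stability theorem. Pichot asked for this in the probability-measure-preserving setting \cite[Question 1.2]{Pic1}; see also \cite{Pic2}. No measure is needed.

\begin{thmA}\label{D}
Let $p:S\to X$ be a countable-to-one Borel map of standard Borel spaces, and put $S_\omega=p^{-1}(\omega)$ for each $E$-class $\omega$. Let sets $v_x\subset S_{[x]}$ be given such that $\{(x,s)\mid s\in v_x\}$ is Borel and $v_x\mathbin{\triangle}v_y$ is finite for $(x,y)\in E$. Let $V_\omega$ be the set of $v\subset S_\omega$ with $v\mathbin{\triangle}v_x$ finite for $x\in\omega$. Then one can assign to each class $\omega$, in a Borel way, a tree with vertex set $V_\omega$. The edges of all these trees form a standard Borel space.
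\end{thmA}

\subsection{The degree bound}

A Borel graph whose components are quasi-trees of bounded degree is Borel quasi-isometric to a Borel acyclic graph \cite[Theorem 1.2]{CPTT}. The next theorem shows that local finiteness does not suffice for this. Neither does it suffice in Theorem \ref{A} (ii) (Remark \ref{sharp}). Thus the metric conclusion has to be given up along with the degree bound.

\begin{thmA}\label{E}
There is a locally finite Borel graph $(X,G)$ with the following properties:
\begin{enumerate}
\item As an abstract graph, $G$ is Lipschitz equivalent to an acyclic graph on $X$.
\item If $(Y,T)$ is a locally countable Borel acyclic graph, then no Borel reduction of $E_G$ to $E_T$ is a quasi-isometric embedding on every component of $G$, even with constants depending on the component.
\end{enumerate}
\end{thmA}

\subsection{Outline of the paper}

Section \ref{spre} collects operations on block decompositions and wall systems. Section \ref{stree} contains the main construction. Section \ref{scoh} describes the cohomology by cocycles, and section \ref{sproof} proves the theorems.

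Several ingredients come from earlier work. Coloring a family of cuts by nested subfamilies and treating the colors in turn is the method of \cite{CPTT} and \cite{Ish}. Exhausting by a chain of free factors goes back to Swan for groups. For equivalence relations, the closest argument is that of \cite{CTT}, which builds coherent treeings along a filtration of a median subalgebra of a finite product of trees. Our new step is Proposition \ref{corner}, which produces a suitable filtration for an arbitrary wall system by adding certain intersections of walls.

\section{Preliminaries}\label{spre}

\subsection{Borel conventions}

By the Lusin--Novikov theorem \cite[Theorem 18.10]{Kec}, a Borel relation with countable sections is a countable disjoint union of graphs of Borel partial functions. We use this without mention to make Borel choices from countable sets and to quantify over such sets. The \emph{least} element of a finite set refers to a fixed Borel linear order on the ambient standard Borel space.

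\begin{lem}\label{pairs}
Let $F$ be a countable Borel equivalence relation on $Z$, let $S$ be a standard Borel space, and let $W\subset S\times Z$ be Borel with countable sections $W_s$. Then the pairs $(s,\sigma)$, where $\sigma$ is an $F$-class meeting $W_s$, are in bijection with a Borel subset of $W$ that contains one point $(s,z)$ with $z\in\sigma$ for each of them.
\end{lem}

\begin{proof}
Write $W$ as the union of the graphs of Borel partial functions $f_n$. Represent $(s,\sigma)$ by $(s,f_n(s))$, where $n$ is least with $f_n(s)\in\sigma$.
\end{proof}

The argument for the next lemma is from \cite[Section 4]{KST}. Only the out-degrees are assumed finite.

\begin{lem}\label{color}
Let $D\subset S\times S$ be an irreflexive Borel relation with finite sections $D_s=\{t\mid(s,t)\in D\}$. Then there is a Borel map $\chi:S\to\N$ with $\chi(s)\neq\chi(t)$ for all $(s,t)\in D$.
\end{lem}

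\begin{proof}
Let $\{U_n\}_{n\in\N}$ be a Boolean algebra of Borel sets separating the points of $S$. Let $\chi(s)$ be the least $n$ with $s\in U_n$ and $D_s\cap U_n=\varnothing$.
\end{proof}

\subsection{Block decompositions}

Let $\cB$ be a Borel block decomposition of $E$. Two blocks share at most one point, and the block containing an edge $(x,y)$ of $G_\cB$ consists of $x$, $y$ and their common neighbors. A \emph{flag} is a pair $(x,\beta)$ with $x\in\beta\in\cB$. Enumerate the neighbors of each $x$ in a Borel way, and represent $(x,\beta)$ by $(x,y)$, where $y$ is the first neighbor in $\beta$. This makes the set $Z_\cB$ of flags a standard Borel space.

Belonging to the same block is a countable Borel equivalence relation $F_\cB$ on $Z_\cB$. The map $\pi:(x,\beta)\mapsto x$ sends each $F_\cB$-class bijectively onto a block. A function on $\cB$ is called Borel if it is Borel as a function on $Z_\cB$.

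\begin{lem}\label{replace}
Let a tree be the union of edge-disjoint subtrees $\cT_i$. Let $V_i$ be a non-empty set of vertices of $\cT_i$ containing all those shared with other subtrees. Replace each $\cT_i$ by a tree that contains $V_i$ and whose other vertices are new. Then the result is a tree.
\end{lem}

\begin{proof}
It is clearly connected. A simple cycle would split into at least two segments, each lying in one of the new trees and joining distinct points of the corresponding $V_i$, with consecutive segments in different trees. Replacing each segment by the geodesic in $\cT_i$ would give a non-trivial closed walk without backtracking in the original tree.
\end{proof}

Apply this lemma to the stars of the blocks in the incidence trees. We find that if $\cB'$ is a Borel block decomposition of $F_\cB$, then $\{\pi(\beta')\mid\beta'\in\cB'\}$ is a Borel block decomposition of $E$. We say that it is obtained by \emph{substituting} $\cB'$ into $\cB$. We may also substitute into a Borel set of blocks only and keep the others.

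\begin{lem}\label{glue}
Let $K_0\subset K_1\subset\cdots$ be Borel equivalence relations with union $E$. For $n\geq1$, let $\cB_n$ be a Borel block decomposition of $K_n$ in which every non-singleton $K_{n-1}$-class is a block. Then the non-singleton $K_0$-classes, together with the blocks of each $\cB_n$ that are not $K_{n-1}$-classes, form a Borel block decomposition of $E$.
\end{lem}

\begin{proof}
Let $\cB^0$ consist of the non-singleton $K_0$-classes. Obtain $\cB^n$ by substituting $\cB^{n-1}$ into those blocks of $\cB_n$ that are $K_{n-1}$-classes. Then $\cB^n$ is a Borel block decomposition of $K_n$ containing $\cB^{n-1}$. The family in the statement is $\bigcup_n\cB^n$, and an increasing union of trees is a tree.
\end{proof}

\begin{lem}\label{stars}
If there is a Borel function $o$ sending each block of $\cB$ to a point of its $E$-class, then $E$ is treeable.
\end{lem}

\begin{proof}
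Let $q(\beta)$ be the point of $\beta$ nearest to $o(\beta)$ in the incidence tree. Substitute into $\beta$ the pairs $\{q(\beta),x\}$ with $x\in\beta\setminus\{q(\beta)\}$. All blocks now have two points, so they are the edges of a treeing.
\end{proof}

\begin{rmk}\label{free}
We write $E'=F_1\ast F_2$ if $F_1$ and $F_2$ generate $E'$ and no closed sequence of points alternates between non-trivial $F_1$-steps and non-trivial $F_2$-steps. Given $\cB$, let $Y=X\sqcup Z_\cB$, let $T$ join each flag $z$ to $\pi(z)$, and extend $F_\cB$ by equality on $X$ to a relation $F$ on $Y$. Then $T$ is acyclic, and $E_T$ and $F$ generate a relation $E'$ that restricts to $E$ on the complete section $X$. A closed alternating sequence would give a closed walk without backtracking in an incidence tree. Hence $E'=E_T\ast F$.

Conversely, if $E'=E_T\ast F$ with $T$ acyclic, then the edges of $T$ and the non-singleton $F$-classes form a Borel block decomposition of $E'$.
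\end{rmk}

\subsection{Wall systems}

A Borel wall system $\cC$ has countably many walls in each class, and each wall occurs in it finitely often. So we may delete repetitions and add complements in a Borel way. Neither operation changes $K(\cC)$ or the sets that are divided, and we perform them when convenient.

Let $F$ be a countable Borel equivalence relation on $Z$, and let $\pi:Z\to X$ be a countable-to-one Borel map with $(\pi\times\pi)(F)\subset E$. The \emph{pullback} of $\cC$ to $F$ consists of those sets $\pi^{-1}(A)\cap\sigma$, with $A\in\cC$ and $\sigma$ an $F$-class, that are walls of $F$. It is a Borel wall system by Lemma \ref{pairs}. If $F\subset E$ and $\pi$ is the identity, we denote it by $\cC|_F$.

Two walls $A,B$ of one class are \emph{nested} if one of $A\cap B$, $A\cap\ol{B}$, $\ol{A}\cap B$ and $\ol{A}\cap\ol{B}$ is empty. A \emph{Borel treeset} is a Borel wall system in which any two walls of the same class are nested. Borel subfamilies and pullbacks of Borel treesets are Borel treesets.

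A Borel block decomposition is \emph{adapted} to $\cC$ if it has the two properties in Theorem \ref{A} (i).

\section{Structure trees}\label{stree}

\subsection{A single treeset}

We use Dunwoody's structure tree in the following form; see \cite[Chapter II]{DD} or \cite[Section 3.1]{Ish}.

\begin{prop}\label{dunwoody}
Let $\cC$ be a nested set of non-empty proper subsets of a set $\omega$, closed under complementation, such that any two points are separated by finitely many members. Then there are a tree $\cT$, a map $\rho$ from $\omega$ to the vertices of $\cT$, and a bijection from the oriented edges of $\cT$ to $\cC$, under which an oriented edge corresponds to the $\rho$-preimage of the half-tree that it points to.
\end{prop}

Let $\cC$ be a Borel treeset of $E$, and apply the proposition to each class. The edges of the resulting trees are the pairs $e=\{A,\ol{A}\}$, so they form a standard Borel space. The vertices need not. However, the relative positions of edges and of the vertices $\rho(x)$ are determined by inclusions and are therefore Borel. For example, if $x\in A$, then the edges strictly between $e$ and $\rho(x)$ correspond to the walls $B$ with $x\in B\subsetneq A$.

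Suppose that each edge $e$ is given, in a Borel way, a non-empty subset $N(e)$ of its class such that
\begin{equation}\label{eqN}
x\in N(e)\ \Longrightarrow\ x\in N(e')\text{ for every edge $e'$ between $e$ and $\rho(x)$.}
\end{equation}
Let $h(e)$ be the minimum, over $x\in N(e)$, of the number of edges strictly between $e$ and $\rho(x)$. Choose in a Borel way a point $x(e)$ attaining it. If $h(e)>0$, let $e^+$ be the edge following $e$ on the path to $\rho(x(e))$. Then $x(e)\in N(e^+)$ and $h(e^+)<h(e)$. Hence we can define
\[
a(e)=\begin{cases}x(e)&\text{if }h(e)=0,\\ a(e^+)&\text{if }h(e)>0.\end{cases}
\]
By induction on $h(e)$, the edges $e$ with $a(e)=x$, together with the vertex $\rho(x)$, form a subtree $\cT_x$. For a vertex $v$, put $\beta_v=\{x\mid v\in\cT_x\}$.

\begin{lem}\label{mark}
The sets $\beta_v$ with at least two points form a Borel block decomposition of $E$, and no wall of $\cC$ divides any of them.
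\end{lem}

\begin{proof}
The subtrees $\cT_x$ partition the edges. Replace each $\cT_x$ by the star that joins a new vertex $x$ to all vertices of $\cT_x$. By Lemma \ref{replace}, this gives a tree for each class. It is the incidence graph of the family $(\beta_v)_v$, and it remains a tree when we delete the leaves $v$ with $|\beta_v|=1$. Two points lie in a common $\beta_v$ exactly when their subtrees meet, which is a Borel condition.

Let $e$ be an edge, and let $A$ be the wall on the side of $e$ opposite to $v$. If $x\in\beta_v\cap A$, then $\cT_x$ contains both $v$ and $\rho(x)$, so it contains $e$. Thus $\beta_v\cap A\subset\{a(e)\}$.
\end{proof}

\begin{prop}\label{one}
Every Borel treeset has an adapted block decomposition.
\end{prop}

\begin{proof}
Apply Lemma \ref{mark} with $N(e)$ the whole class. The $K(\cC)$-classes are the non-empty sets $\rho^{-1}(v)$, and $\rho^{-1}(v)\subset\beta_v$. Consider the blocks $\beta_v$ with $\rho^{-1}(v)\neq\varnothing$. For each flag $(x,\beta_v)$ with $\rho(x)\neq v$, choose a point $x'\in\rho^{-1}(v)$ in a Borel way. Substitute into $\beta_v$ the pairs $\{x,x'\}$ and, unless it is a singleton, the set $\rho^{-1}(v)$. The result is adapted.
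\end{proof}

\begin{prop}\label{onelip}
Theorem \ref{A} \textup{(ii)} holds when $\cC$ is a Borel treeset.
\end{prop}

\begin{proof}
Let $r$ bound the diameters of the sets $\partial_GA$. A wall is determined by its outgoing edges. So there is $M$ such that the endpoints of any edge of $G$ are separated by at most $M$ walls.

For $e=\{A,\ol{A}\}$, put $N(e)=\partial_GA$. If $x\in N(e)$, then $e$ lies on the path from $\rho(x)$ to $\rho(y)$ for some neighbor $y$ of $x$. This gives \eqref{eqN} and $h(e)<M$. Since $x(e)\in N(e)\cap N(e^+)$ when $h(e)>0$, induction on $h(e)$ yields
\[
d_G(a(e),y)\leq r(h(e)+1)\leq rM\quad\text{for all }y\in N(e).
\]
Let $\cB$ be given by Lemma \ref{mark}, and put $G'=G_\cB\cap G^{2rM+1}$. Let $(x,y)\in G$, and let $e_1,\dots,e_k$ be the path from $\rho(x)$ to $\rho(y)$. Then $k\leq M$ and $x,y\in N(e_i)$ for all $i$. Consecutive terms of the sequence $x,a(e_1),\dots,a(e_k),y$ lie in a common $\beta_v$, so they are equal or adjacent in $G'$. Hence $G\subset(G')^{M+1}$.
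\end{proof}

\subsection{Countably many treesets}

\begin{lem}\label{finite}
A union of finitely many Borel treesets has an adapted block decomposition.
\end{lem}

\begin{proof}
Let $\cC=\cC_1\cup\dots\cup\cC_k$, and use induction on $k$. Take $\cB$ adapted to $\cC_k$. The pullback of $\cC_1\cup\dots\cup\cC_{k-1}$ to $F_\cB$ has an adapted block decomposition, which we substitute into $\cB$. No wall of $\cC$ divides a resulting block. A non-singleton $K(\cC)$-class lies in a $K(\cC_k)$-class $\beta\in\cB$. Within $\beta$ it is a class of points not separated by the pullback, so it becomes a block.
\end{proof}

\begin{lem}\label{filtration}
Let $\cP$ be a class of Borel wall systems, closed under Borel subfamilies and pullbacks, all of whose members have adapted block decompositions. Let $\cC=\bigsqcup_{n\geq1}\cC_n$ be a Borel partition of a Borel wall system, and put
\begin{equation}\label{eqK}
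K_n=K\Bigl(\bigcup_{m>n}\cC_m\Bigr)\qquad(n\geq0).
\end{equation}
If $\cC|_{K_n}\in\cP$ for all $n\geq1$, then $\cC$ has an adapted block decomposition.
\end{lem}

\begin{proof}
The relations $K_n$ increase and $K_0=K(\cC)$. Their union is $E$, because each pair is separated by finitely many walls.

Fix $n\geq1$. Since $K(\cC_n|_{K_n})=K_{n-1}$, there is a Borel block decomposition $\cB$ of $K_n$ in which every non-singleton $K_{n-1}$-class is a block. The pullback of $\cC|_{K_n}$ to $F_\cB$ belongs to $\cP$, so it has an adapted block decomposition. Substitute this into the blocks of $\cB$ that are not $K_{n-1}$-classes, and call the result $\cB_n$. Each block of $\cB_n$ is either a $K_{n-1}$-class or is divided by no wall of $\cC$. Lemma \ref{glue} now gives a decomposition adapted to $\cC$.
\end{proof}

\begin{cor}\label{countable}
A Borel wall system that is a union of countably many Borel treesets has an adapted block decomposition.
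\end{cor}

\begin{proof}
We may assume that the treesets $\cC_1,\cC_2,\dots$ are disjoint. The walls of $\cC_m$ with $m>n$ separate no pair in $K_n$, so $\cC|_{K_n}$ is a union of $n$ Borel treesets. Apply Lemmas \ref{finite} and \ref{filtration}.
\end{proof}

\subsection{Adding corners}

We now reduce an arbitrary wall system to the previous case, one level at a time. As in the theory of cuts of a graph, we pass from two walls to one of their four corners. Only corners whose level is higher than that of both walls are added, and this keeps the system finitely separating.

\begin{prop}\label{corner}
Every Borel wall system $\cC$ is contained in a Borel wall system $\cC'$ with $K(\cC')=K(\cC)$ and with a Borel partition $\cC'=\bigsqcup_{n\geq1}\cC'_n$ such that, for the relations $K_n$ defined from this partition as in \eqref{eqK}, each $\cC'|_{K_n}$ is a union of countably many Borel treesets.
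\end{prop}

\begin{proof}
Assume that $\cC$ is closed under complementation.

\emph{Step 1: levels.} Choose Borel maps $\varphi_1,\varphi_2,\dots:X\to X$ whose graphs have union $E$, and a Borel map $p:\cC\to X$ with $p(A)\in A$. For $(x,y)\in E$, let $w(x,y)$ be the least $n\geq1$ such that
\[
x,y\in\{\varphi_1(p(A)),\dots,\varphi_n(p(A))\}\quad\text{for every $A\in\cC$ separating $x$ and $y$.}
\]
It exists because there are finitely many such $A$. The function $w$ is symmetric and Borel. For any wall $A$ of $E$, put
\begin{align*}
\partial_nA&=\{x\mid A\text{ separates $x$ from some $y$ with }w(x,y)\leq n\},\\
\ell(A)&=\min\{w(x,y)\mid x\in A,\ y\in\ol{A}\}.
\end{align*}
We call $\ell(A)$ the \emph{level} of $A$. Both $\partial_nA$ and $\ell(A)$ are unchanged under complementation. By the choice of $w$, the set $\partial_nA$ is finite for all $A\in\cC$ and all $n$.

\emph{Step 2: the enlargement.} Call a pair $(A,B)$ of walls \emph{rising} if $A\cap B\neq\varnothing$ and
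\[
\ell(A\cap B)>\max\{\ell(A),\ell(B)\}.
\]
Put $\cC^0=\cC$. Obtain $\cC^{k+1}$ from $\cC^k$ by adding $A\cap B$ and its complement for every rising pair of walls of $\cC^k$.

We check by induction that $\cC^{k+1}$ is a Borel wall system. The rising pairs form a Borel subset of $\cC^k\times\cC^k$, which indexes the new walls. Fix $(x,y)\in E$. We must show that finitely many rising pairs satisfy $x\in A\cap B$ and $y\notin A\cap B$. By symmetry we may assume $y\notin A$, which leaves finitely many choices of $A$. For each of them, fix $u\in A$ and $u'\in\ol{A}$ with $w(u,u')=\ell(A)$. If $(A,B)$ is rising, then $A\cap B$ does not separate $u$ and $u'$. Since $u'\notin A$, it follows that $u\notin B$. Hence $B$ separates $x$ and $u$, which leaves finitely many choices of $B$.

Every wall that first appears in $\cC^k$ has level greater than $k$. Indeed, this holds for $k=0$, and a wall that first appears in $\cC^{k+1}$ comes from a rising pair with a member that first appears in $\cC^k$. A wall separating $x$ and $y$ has level at most $w(x,y)$. So if it belongs to $\cC'=\bigcup_k\cC^k$, then it belongs to $\cC^{w(x,y)}$. Therefore $\cC'$, with repetitions deleted, is a Borel wall system. Clearly $K(\cC')=K(\cC)$. Since $\partial_n(A\cap B)\subset\partial_nA\cup\partial_nB$, the set $\partial_nA$ is finite for all $A\in\cC'$ and all $n$.

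\emph{Step 3: coloring.} Let $\cC'_n$ be the set of walls of $\cC'$ of level $n$, and fix $n$. Only walls of level at most $n$ contribute to $\cC'|_{K_n}$. For two distinct such walls, write $A\to B$ if $B$ separates two points of $\partial_nA$. As $\partial_nA$ is finite, each $A$ has finitely many successors. Lemma \ref{color} gives a Borel coloring $\chi$ by $\N$ such that $\chi(A)\neq\chi(B)$ whenever $A\to B$.

Let $A\neq B$ be walls of the same color in the same $E$-class. Then $\partial_nA$ lies on one side of $B$, and $\partial_nB$ lies on one side of $A$. After passing to complements, which does not affect nestedness, we may assume that
\[
\partial_nA\cap B=\varnothing\quad\text{and}\quad\partial_nB\cap A=\varnothing.
\]
If $x\in A\cap B$ and $w(x,y)\leq n$, then $y\in A\cap B$, since $x\notin\partial_nA\cup\partial_nB$. So either $A\cap B$ is empty, or it has level greater than $n$. In the latter case $(A,B)$ is rising and $A\cap B\in\cC'$. In both cases $A\cap B$ is a union of $K_n$-classes.

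Let $\sigma$ be a $K_n$-class of which $A\cap\sigma$ and $B\cap\sigma$ are both walls. Then $\sigma\not\subset A\cap B$, so $\sigma\cap A\cap B=\varnothing$, and the two walls are nested. Thus each color class restricts to a Borel treeset of $K_n$.
\end{proof}

\section{Cohomology of equivalence relations}\label{scoh}

\subsection{Cocycles}

A \emph{space over $X$} is a standard Borel space $S$ with a countable-to-one Borel map $p:S\to X$. Put $S_\omega=p^{-1}(\omega)$, and let $R[S_\omega]$ be the free $R$-module on $S_\omega$. An \emph{$S$-cocycle} of $E$ is a map $(x,y)\mapsto c(x,y)\in R[S_{[x]}]$ on $E$ such that $(x,y,s)\mapsto c(x,y)(s)$ is Borel and $c(x,y)+c(y,z)=c(x,z)$. It is a \emph{coboundary} if $c(x,y)=b(y)-b(x)$ for a Borel map $x\mapsto b(x)\in R[S_{[x]}]$. A \emph{cocycle} is an $S$-cocycle for some $S$.

Every space over $X$ embeds in $\hX$ over $X$, and it is isomorphic to $\hX$ over $X$ if all its fibers are infinite. So every cocycle can be viewed as an $\hX$-cocycle. By restriction of coordinates, this does not affect whether it is a coboundary. The algebra $R_E$ acts on $\hX$-cocycles from the right, by multiplying the row vector $c(x,y)$ by a matrix. We identify $X$ with $X\times\{0\}$, and write $u_0\in X$ for the first coordinate of $u\in\hX$.

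Let $I$ be the kernel of the surjection $R_E\to\cL$, $a\mapsto a1$. It consists of the matrices whose rows have sum zero.

\begin{lem}\label{hom}
The formula $\theta(a)(u,\cdot)=\sum_va(u,v)c(u,v)$ gives a bijection between the $\hX$-cocycles $c$ of $\hE$ and the left $R_E$-homomorphisms $\theta:I\to R_E$.
\end{lem}

\begin{proof}
For an $\hE$-class $\omega$, let $I_\omega\subset R[\omega]$ consist of the elements of sum zero. A cocycle $c$ defines linear maps $\theta_\omega:I_\omega\to R[\omega]$ by $v-u\mapsto c(u,v)$. The formula applies these maps to each row, so it defines a homomorphism, and this homomorphism determines $c$.

Conversely, let $\theta$ be a homomorphism. It commutes with left multiplication by the matrix units $e_{uv}$, $(u,v)\in\hE$. Using $e_{uu}$, we see that the $u$-th row of $\theta(a)$ is a linear function of the $u$-th row of $a$. Using $e_{uv}$, we see that this function $\theta_\omega$ depends only on the class $\omega$ of $u$. Put $c(u,v)=\theta_\omega(v-u)$. If $\varphi$ is a Borel map with graph in $\hE$, then $c(u,\varphi(u))$ is the $u$-th row of $\theta(a)$, where $a\in I$ has rows $\varphi(u)-u$. Countably many such graphs cover $\hE$, so $c$ is Borel.
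\end{proof}

\begin{prop}\label{dictionary}
\begin{enumerate}
\item The right $R_E$-module $\Ho^1(E,R_E)$ is the module of $\hX$-cocycles of $E$ modulo coboundaries.
\item We have $\cd_R(E)\leq1$ if and only if $E$ has an $R$-linear treeing.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The sequence $0\to I\to R_E\to\cL\to0$ identifies $\Ho^1(E,R_E)$ with $\Hom_{R_E}(I,R_E)$ modulo the maps $a\mapsto ab$, $b\in R_E$. Under Lemma \ref{hom}, these maps are the coboundaries of $\hE$. Restriction from $\hE$ to $E$ and pullback by $u\mapsto u_0$ are mutually inverse modulo coboundaries, because
\[
c(u,v)-c(u_0,v_0)=c(v_0,v)-c(u_0,u).
\]

(ii) By the same sequence, $\cd_R(E)\leq1$ if and only if $I$ is projective. The set $\hE$, with the map $(u,v)\mapsto u_0$, is a space over $X$ with infinite fibers, so we may identify it with $\hX$. Then $\partial$ becomes a matrix in $I$. The map $a\mapsto a\partial$ from $R_E$ to $I$ is onto, since the $u$-th row of an element $a$ of $I$ equals $\sum_va(u,v)\,\partial(u,v)$. Thus $I$ is projective if and only if this map has a right inverse. By Lemma \ref{hom}, this means that $\hE$ has an $R$-linear treeing.

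An $R$-linear treeing of $\hE$ gives one of $E$ by restricting it and applying $u\mapsto u_0$ to all points. If $c$ is one of $E$, then $(u,v)\mapsto c(u_0,v_0)+(v_0,v)-(u_0,u)$ is one of $\hE$.
\end{proof}

\subsection{Cocycles and blocks}

An $S$-cocycle $c$ is \emph{trivial on} a Borel block decomposition $\cB$ if there is a Borel map $(x,\beta)\mapsto b(x,\beta)\in R[S_{[x]}]$ on $Z_\cB$ such that
\begin{equation}\label{eqb}
c(x,y)=b(y,\beta)-b(x,\beta)\quad\text{for all }x,y\in\beta\in\cB.
\end{equation}

\begin{lem}\label{walls}
For every cocycle $c$ there is a Borel wall system $\cC$ such that $c$ is trivial on every Borel block decomposition whose blocks are divided by no wall of $\cC$.
\end{lem}

\begin{proof}
Let $c$ be an $S$-cocycle. For $s\in S$, define $f_s$ on the class of $p(s)$ by $f_s(x)=c(p(s),x)(s)$. Then $c(x,y)(s)=f_s(y)-f_s(x)$. Let $\cC$ consist of the level sets $f_s^{-1}(t)$ that are walls, indexed by the pairs $(s,t)$ with $t$ in the countable set of values of $c$. Such a wall separates $x$ and $y$ only if $c(x,y)(s)\neq0$ and $t\in\{f_s(x),f_s(y)\}$. Hence $\cC$ is a Borel wall system.

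If no wall of $\cC$ divides $\beta$, then each $f_s$ takes at most one value more than once on $\beta$. Let $f_s(\beta)$ be this value, or $0$ if there is none, and put
\[
b(x,\beta)(s)=f_s(x)-f_s(\beta).
\]
Fix $y\in\beta\setminus\{x\}$. If $b(x,\beta)(s)\neq0$, then the value $f_s(x)$ is not repeated on $\beta$, and so $c(x,y)(s)\neq0$. Thus $b(x,\beta)$ is finitely supported. It is Borel and satisfies \eqref{eqb}.
\end{proof}

Let $\cB$ be a Borel block decomposition. For $(x,y)\in E$, let $x=x_0,\beta_1,x_1,\dots,\beta_k,x_k=y$ be the path in the incidence tree. The \emph{path cocycle} of $\cB$ is the $Z_\cB$-cocycle
\[
c_\cB(x,y)=\sum_{i=1}^k\bigl((x_i,\beta_i)-(x_{i-1},\beta_i)\bigr).
\]

\begin{lem}\label{blocks}
Every cocycle of $E$ is trivial on $\cB$ if and only if every cocycle of $F_\cB$ is a coboundary. In this case $\Ho^1(E,R_E)$ is generated by the class of $c_\cB$.
\end{lem}

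\begin{proof}
Suppose that every cocycle of $E$ is trivial on $\cB$. Let $c'$ be an $S$-cocycle of $F_\cB$, and view $S$ as a space over $X$ through $\pi$. With the notation above,
\[
c(x,y)=\sum_{i=1}^kc'\bigl((x_{i-1},\beta_i),(x_i,\beta_i)\bigr)
\]
defines an $S$-cocycle of $E$. Take $b$ as in \eqref{eqb}, and restrict $b(x,\beta)$ to the coordinates lying over the flags of $\beta$. This exhibits $c'$ as a coboundary.

Conversely, suppose that every cocycle of $F_\cB$ is a coboundary, and let $c$ be an $S$-cocycle of $E$. By Lemma \ref{pairs}, the pairs $(s,\beta)$ with $\beta$ a block in the class of $p(s)$ form a space $S'$ over $Z_\cB$, in which $(s,\beta)$ lies over a flag of $\beta$. The formula
\[
c'\bigl((x,\beta),(y,\beta)\bigr)(s,\beta)=c(x,y)(s)
\]
defines an $S'$-cocycle of $F_\cB$. Writing it as a coboundary gives \eqref{eqb}.

Finally, let $c$ be an $\hX$-cocycle satisfying \eqref{eqb}. Embed $Z_\cB$ in $\hX$, and regard $b$ as the element of $R_E$ with rows $b(x,\beta)$ at the flags and zero rows elsewhere. Summing \eqref{eqb} along paths gives $c=c_\cB b$.
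\end{proof}

\section{Proof of the theorems}\label{sproof}

\subsection{Proof of Theorem \ref{A}}

\begin{proof}[Proof of \textup{(i)}]
Let $\cP$ be the class of Borel wall systems that are unions of countably many Borel treesets. By Corollary \ref{countable}, Lemma \ref{filtration} applies to $\cP$ and to the system $\cC'$ of Proposition \ref{corner}. A block decomposition adapted to $\cC'$ is adapted to $\cC$.
\end{proof}

\begin{proof}[Proof of \textup{(ii)}]
First, $\cC$ is a union of finitely many Borel treesets, as in \cite[Lemma 3.13]{Ish}. Indeed, let $A$ and $B$ be walls of one class, neither of which separates two points of the $G$-boundary of the other. As in Step 3 of Proposition \ref{corner}, one of their corners has no outgoing edge, so it is empty. Hence walls that are not nested have boundaries at uniformly bounded distance. After repetitions are deleted, non-nestedness is thus a Borel graph of bounded degree on $\cC$. It has a finite Borel coloring by \cite[Proposition 4.6]{KST}.

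We use induction on the number of treesets. Apply Proposition \ref{onelip} to the last one to get $\cB$ and $G'$. Let $H$ be the graph on $Z_\cB$ joining $(x,\beta)$ and $(y,\beta)$ when $(x,y)\in G'$. Since $G'\subset G_\cB$, a simple $G'$-path between two points of a block stays in that block. Therefore $E_H=F_\cB$, and $\pi$ embeds each component of $H$ isometrically in $G'$.

The sets $\partial_{G'}A$, $A\in\cC$, have uniformly bounded diameters, because $G'$ is Lipschitz equivalent to $G$. So the induction hypothesis applies to $H$ and the pullbacks of the remaining treesets. It gives a block decomposition $\cB'$ of $F_\cB$ and a graph $H'\subset G_{\cB'}$ Lipschitz equivalent to $H$. Substitute $\cB'$ into $\cB$, and take the graph $(\pi\times\pi)(H')$, which is Lipschitz equivalent to $G'$.
\end{proof}

\begin{rmk}\label{recover}
Theorem \ref{ish} follows from (ii) and the description of $\Ho^1(G,R_G)$ in \cite{Ish}. If this module is finitely generated, then for some $k$ it is generated by the family $\cC$ of all walls with $\diam_G(\partial_GA)\leq k$ \cite[Proposition 4.22 (i)]{Ish}. Take $\cB$ and $G'$ from (ii), define $H$ from them as in the proof, and take $Y$ and $T$ from Remark \ref{free}. The inclusion of $(X,G)$ in $(Y,T\ast H)$ is a Borel quasi-isometry between graphs with uniformly bounded degrees. By \cite[Lemma 4.23]{Ish}, the pullback of $\cC$ generates $\Ho^1(H,R_H)$. This pullback consists of singletons and their complements, so $\Ho^1(H,R_H)=0$. Then $H$ is uniformly at most one-ended by \cite[Proposition 4.22 (ii)]{Ish}.
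\end{rmk}

\subsection{Proof of Theorem \ref{B}}

\begin{proof}[Proof of \textup{(i)}]
By Proposition \ref{dictionary}, $\Ho^1(E,R_E)=0$ means that every cocycle is a coboundary.

Let $E$ be freely indecomposable, and let $c$ be a cocycle. By Lemma \ref{walls} and Theorem \ref{A}, there are $\cB$ and $b$ satisfying \eqref{eqb}. Let $U$ be a Borel set showing that $\cB$ is inessential. For $u\in U$, put $b_0(u)=0$ if $U\cap[u]=\{u\}$. Otherwise put $b_0(u)=b(u,\beta)$, where $\beta$ is the block containing $U\cap[u]$. Then $b_1(x)=b_0(u)+c(u,x)$ does not depend on $u\in U\cap[x]$, and $c(x,y)=b_1(y)-b_1(x)$.

Conversely, suppose that every cocycle is a coboundary, and let $\cB$ be a Borel block decomposition. Write $c_\cB(x,y)=b(y)-b(x)$. Let $\delta$ be the linear map sending a flag $(x,\beta)$ to the formal difference $x-\beta$. Then $\delta c_\cB(x,y)=y-x$. So $x-\delta b(x)$ depends only on the class $\omega$ of $x$. It is a finite combination of vertices of the incidence tree with coefficient sum $1$, so its support is non-empty. If the support is a single block, let $U\cap\omega$ be this block. Otherwise the finite subtree spanned by the support contains a point of $X$, and we let $U\cap\omega$ consist of the least such point. The Borel set $U$ shows that $\cB$ is inessential.
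\end{proof}

\begin{proof}[Proof of \textup{(ii)}]
Let $c_1,\dots,c_n$ represent generators of $\Ho^1(E,R_E)$. Apply Theorem \ref{A} to the union of their wall systems from Lemma \ref{walls}. We obtain $\cB$ on which every $c_i$ is trivial. The $\hX$-cocycles that are trivial on $\cB$ form a right submodule containing the coboundaries, so every cocycle is trivial on $\cB$. By Lemma \ref{blocks} and (i), $F_\cB$ is freely indecomposable. So is its extension $F$ in Remark \ref{free}, which gives the required free product.

Conversely, let $E$ be the restriction of $E'=E_T\ast F$ on $Y$ to a complete section $X$, with $T$ acyclic and $F$ freely indecomposable. A Borel retraction $Y\to X$ within classes makes $Y\times\N$ a space over $X$ with infinite fibers. Hence $\widehat{E'}$ is isomorphic to $\hE$, and it suffices to treat $E'$. Let $\cB$ consist of the edges of $T$ and the non-singleton $F$-classes. Then $F_\cB$ is the disjoint union of a relation with two-point classes and a copy of the restriction of $F$ to an invariant Borel set. By (i), all its cocycles are coboundaries. Lemma \ref{blocks} shows that $\Ho^1(E',R_{E'})$ is generated by one element.
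\end{proof}

\subsection{Proof of Theorem \ref{C}}

\begin{proof}
We saw in the introduction that (i) implies (iii), and (ii) is equivalent to (iii) by Proposition \ref{dictionary}. Let $c$ be an $R$-linear treeing. It is an $S$-cocycle for $S=E$, viewed over $X$ by the first coordinate. By Lemma \ref{walls} and Theorem \ref{A}, there are $\cB$ and $b$ satisfying \eqref{eqb}. For $x,y\in\beta\in\cB$, we have
\[
\partial b(y,\beta)-\partial b(x,\beta)=y-x.
\]
Thus $x-\partial b(x,\beta)$ depends only on $\beta$. It is a finite combination of points of the class of $\beta$ with coefficient sum $1\neq0$. Let $o(\beta)$ be the least point of its support. By Lemma \ref{stars}, $E$ is treeable.
\end{proof}

\begin{cor}\label{median}
Let $G$ be a locally countable Borel graph whose components are median graphs. If the relation of lying in the same hyperplane is smooth on the edges of $G$, then $E_G$ is treeable.
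\end{cor}

\begin{proof}
In a median graph, distinct vertices are separated by a finite positive number of half-spaces, and a half-space contains the median of three vertices exactly when it contains at least two of them (see \cite[Section 2]{CPTT}). A Borel transversal for the hyperplanes makes the non-trivial half-spaces a Borel wall system. Apply Theorem \ref{A} to it. If a block $\beta$ has at least three points, then all triples of distinct points of $\beta$ have the same median, since no half-space divides $\beta$. Let $o(\beta)$ be this median, or the least point of $\beta$ if $|\beta|=2$, and apply Lemma \ref{stars}.
\end{proof}

\subsection{Proof of Theorem \ref{D}}

\begin{proof}
Let $W=\{(x,v)\mid x\in X,\ v\in V_{[x]}\}$. It is a standard Borel space when $v$ is coded by the finite set $v\mathbin{\triangle}v_x$. An assignment of trees is Borel if the set of pairs $((x,v),(x,v'))$ with $v$ adjacent to $v'$ is Borel.

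Let $E'$ be the relation on $W$ with classes $\omega\times V_\omega$. For $s\in S_\omega$, put $A_s=\omega\times\{v\in V_\omega\mid s\in v\}$. These sets form a Borel wall system $\cC$ of $E'$, whose $K(\cC)$-classes are the sets $\omega\times\{v\}$. Let $\cB$ be adapted to $\cC$. In each incidence tree, contract every set $\omega\times\{v\}$, together with the block that it forms if $|\omega|>1$, to a single vertex $v$. Each remaining block $\beta$ meets $\omega\times\{v\}$ in at most one point, so we may view it as a subset of $V_\omega$. The contracted tree is the incidence graph between $V_\omega$ and these blocks.

We choose a member $q(\beta)$ of each remaining block. If $|\beta|=2$, take the one that is least as a point of $W$. If $|\beta|\geq3$, let $m(\beta)$ be the set of $s$ that belong to at least two members of $\beta$. Since no $A_s$ divides $\beta$, this is also the set of $s$ that belong to at least two of any three given distinct members. Hence $m(\beta)\in V_\omega$. Let $q(\beta)$ be the member of $\beta$ nearest to $m(\beta)$ in the contracted tree. Now join $q(\beta)$ to every other member of $\beta$. By Lemma \ref{replace}, this gives a tree on $V_\omega$, and the construction is Borel.

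An edge $\{v,v'\}$ is coded by $\{(x,v),(x,v')\}$, where $x=p(s)$ and $s$ is the least point of the non-empty finite set $v\mathbin{\triangle}v'$. Thus the edges form a standard Borel space.
\end{proof}

\subsection{Proof of Theorem \ref{E}}

The obstruction is that a Borel tree cannot uniformly shorten long paths in a measure-preserving action of a free group.

\begin{lem}\label{speed}
Let $H$ be the Schreier graph, with respect to a basis, of a free measure-preserving Borel action of the free group of rank two on a standard probability space $(\Omega,\mu)$. Let $T$ be a Borel acyclic graph on $\Omega$ Lipschitz equivalent to $H$. If $H^n\subset T^L$, then $n\leq12L$.
\end{lem}

\begin{proof}
Define the \emph{mass} of a Borel set $Q$ of unoriented edges of $T$ as $\int|f^{-1}(x)|\,d\mu(x)$, where $f:Q\to\Omega$ is a Borel map sending each edge to a point of its orbit. By invariance of $\mu$, this does not depend on $f$. Gaboriau's theorem that treeings realize the cost \cite{Gab} shows that $T$ has mass $2$. Sending an edge with a finite side to its endpoint on that side is injective, as the orbits are infinite. So the set $Q$ of edges with two infinite sides has mass at least $1$.

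By Lipschitz equivalence, there is $r$ such that for every $e\in Q$, all edges of $H$ separated by $e$ lie in the $H$-ball $B$ of radius $r$ around the least endpoint $o$ of $e$. Root the component of $H$ at $o$. Call a vertex \emph{pure} if all its descendants outside $B$, including itself if it is outside $B$, lie on the same side of $e$. Vertices outside $B$ are pure, and $o$ is not. Hence there is an impure vertex $v\in B$ whose children are all pure. Two of its children, $u$ and $u'$, are pure for opposite sides. Choose such a triple $(u,v,u')$ for each $e\in Q$ in a Borel way. If an $H$-geodesic extends $(u,v,u')$ by at least $r$ steps in both directions, then $e$ separates its endpoints.

Let $N(u,v,u')$ be the number of edges of $Q$ assigned to the triple. Let $(x_i)_{i\in\mathbb{Z}}$ be the stationary non-backtracking random walk on $H$ with $x_0$ distributed according to $\mu$. There are $12$ triples with a given middle vertex, so $\mathbb{E}\,N(x_{i-1},x_i,x_{i+1})\geq1/12$ for each $i$. The edges assigned to the triples with $1\leq i\leq k$ are distinct, and they all separate $x_{-r}$ from $x_{k+r+1}$. Therefore
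\[
\frac{k}{12}\leq\mathbb{E}\,d_T(x_{-r},x_{k+r+1})\leq L\left\lceil\frac{k+2r+1}{n}\right\rceil.
\]
Divide by $k$ and let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
Let $\Gamma$ be the free product of free groups $\Gamma_n$ of rank two, $n\geq1$. Take a free measure-preserving Borel action of $\Gamma$ on a standard probability space $(\Omega,\mu)$, and let $H_n$ be the Schreier graph of $\Gamma_n$. On $X=\Omega\times\{1,2,\dots\}$, let $G_0$ join $(x,n)$ to $(x,n+1)$, and join $(x,n)$ to $(y,n)$ when $(x,y)\in H_n$. This graph is acyclic. Obtain $G$ from $G_0$ by joining $(x,n)$ to $(y,n)$ whenever $0<d_{H_n}(x,y)\leq n$. Then $G$ is a locally finite Borel graph, and $d_G=\lceil d_{H_n}/n\rceil$ on each set $\Gamma_nx\times\{n\}$.

(i) Choose a root in each $H_n$-tree $\Gamma_nx\times\{n\}$. Join each vertex of depth $k>0$ to its ancestor whose depth is the largest multiple of $n$ below $k$. This gives a tree contained in $G$, in which vertices at $H_n$-distance at most $n$ are at distance at most $4$. These trees and the edges between consecutive levels form an acyclic graph by Lemma \ref{replace}, and it is Lipschitz equivalent to $G$.

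(ii) Suppose that $\gamma:X\to Y$ is such a reduction. Attach each $x\in X$ to $\gamma(x)$ as a new leaf. We may thus assume that $X\subset Y$ and that on each component of $G$ we have
\[
L^{-1}d_G\leq d_T\leq Ld_G
\]
for some integer $L$. One value of $L$ works over a $\Gamma$-invariant Borel subset of $\Omega$ of positive measure. Restrict to this subset and normalize $\mu$.

Fix $n$, identify $\Omega$ with $\Omega\times\{n\}$, and let $\sigma$ be a $\Gamma_n$-orbit. Assign each vertex of the $T$-component of $\sigma$ to the least of the finitely many points of $\sigma$ nearest to it. The resulting cells are subtrees, and contracting them gives a tree on $\sigma$. These trees form a Borel acyclic graph $T_n$ on $\Omega$ with $d_{T_n}\leq d_T$ on each orbit. In particular, $(H_n)^n\subset(T_n)^L$.

Let $(x,y)\in T_n$. The $T$-geodesic from $x$ to $y$ lies in the union of their two cells. It is also covered by the $T$-geodesics between consecutive points of an $H_n$-path from $x$ to $y$, so each of its vertices is within distance $L$ of $\sigma$. Hence $d_T(x,y)\leq2L+1$ and $d_{H_n}(x,y)\leq nL(2L+1)$. Thus $T_n$ is Lipschitz equivalent to $H_n$. Lemma \ref{speed} gives $n\leq12L$, which is absurd since $n$ was arbitrary.
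\end{proof}

\begin{rmk}\label{sharp}
The half-trees of $G_0$ form a Borel wall system of $E_G$ whose $G$-boundaries have uniformly bounded diameters. Since $G_0$ has degrees at most $6$, a set divided by no half-tree has at most $7$ points. If the conclusion of Theorem \ref{A} (ii) held for $G$, then choosing a spanning tree of $G'$ in each block would give a Borel acyclic graph Lipschitz equivalent to $G$. Theorem \ref{E} excludes this.
\end{rmk}

\end{document}
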